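\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Mp}{\mathrm{Mp}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Dimensions of Talbot profiles]{The graph and range dimensions of Talbot profiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u$ solve the free Schr\"odinger equation on the circle, with discontinuous initial data of bounded variation. We prove that the graph of $|u|^2$ has Hausdorff and box dimension $3/2$ in space at almost every time, and $7/4$ in time at almost every position. These are the values conjectured by Berry in 1996.
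\end{abstract}

\maketitle

\section{Introduction}

\subsection{The fractal Talbot effect.}

For $g:\R\to\R$ and $E\subset\R$ write
\[
G_g(E)=\{(x,g(x)):x\in E\},\qquad R_g(E)=g(E).
\]
We denote Lebesgue measure by $|E|$ and put $e(x)=e^{2\pi ix}$. Given a $1$-periodic function $f:\R\to\C$ of bounded variation, the solution of $4\pi i\,\partial_tu+\partial_x^2u=0$ with initial data $f$ is
\begin{equation}\label{u}
u(t,x)=\sum_{n\in\Z}\widehat f(n)\,e(nx-n^2t/2).
\end{equation}
By Oskolkov \cite{Osk}, the symmetric partial sums converge everywhere and $u$ is bounded. If $t$ is rational, $u(t,\cdot)$ is a finite combination of translates of $f$. This is the Talbot effect. If $f$ has a jump and $t$ is typical, the profile is continuous but very rough.

Berry and Klein \cite{BK} and Berry \cite{Berry} predicted the size of this roughness from the decay of the Fourier coefficients. According to Berry's conjecture, the graph of the density $|u|^2$ has dimension $3/2$ as a function of $x$ for almost every $t$, and dimension $7/4$ as a function of $t$ for almost every $x$.

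The rigorous results known to us concern the upper box dimension. Building on \cite{KR}, Rodnianski \cite{Rod} obtained the value $3/2$ for the real and imaginary parts of $u(t,\cdot)$. Erdo\u{g}an and Tzirakis \cite{ET} treated the cubic equation. Chousionis, Erdo\u{g}an and Tzirakis \cite{CET} obtained $3/2$ for the density when $f$ is a step function with jumps at rational points. In the other directions of space-time, Erdo\u{g}an and Shakan \cite{ES} proved bounds which do not match, for example $7/4$ and $19/10$ on typical lines of rational slope. As far as we know, the Hausdorff dimension has not been determined in any direction.

A lower bound for the box dimension only requires large oscillations, whereas for the Hausdorff dimension one must control how the values are distributed. For Weierstrass functions this step took several decades, see \cite{Hunt,Shen,RS} and, for non-integer bases, \cite{W26}. Those functions are built from lacunary frequencies, and the series \eqref{u} is not.

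\subsection{A general lower bound.}

Let $0<\alpha<1$. For a real or complex Borel function $g$ put
\[
g_{x,r}(w)=2^{\alpha r}\big(g(x+2^{-r}w)-g(x)\big),\qquad w\in[-1,1].
\]
We regard $g_{x,r}$ as a point of $L^0[-1,1]$, with the topology of convergence in measure. A random function $Y$ is the \emph{$\alpha$-tangent} of $g$ at $x$ if the law of $g_{x,r}$, with $r$ uniform in $[0,N]$, converges weakly to the law of $Y$ as $N\to\infty$. A real random function $Y\in L^2[-1,1]$ is \emph{spread} if, for every $\eta>0$,
\begin{equation}\label{spread}
\lim_{\epsilon\to0}\PP\Big(\big|\{w\in[-1,1]:|Y(w)|\le\epsilon\}\big|\ge\epsilon^{1-\eta}\Big)=0 .
\end{equation}

\begin{theorem}\label{general}
Suppose that the Borel function $g:\R\to\R$ has a spread $\alpha$-tangent at almost every point. Then for every Borel set $E$ with $|E|>0$,
\[
\dim_H G_g(E)\ge 2-\alpha,\qquad \dim_H R_g(E)=1 .
\]
\end{theorem}

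This is a counting version of the local entropy averages of Hochman and Shmerkin \cite{HS}. Most of our work lies in checking its hypothesis.

\subsection{Main result.}

Let $\Phi:\C\to\R$ be locally Lipschitz, and differentiable with non-zero gradient outside a countable set. Examples are $|z|^2$, $|z|$, $\Re z$ and $\operatorname{Im}z$.

\begin{theorem}\label{main}
Let $f$ be $1$-periodic and of bounded variation, with $f(y+)\ne f(y-)$ for some $y$.
\begin{itemize}
\item[(a)] For almost every $t$, the function $g(x)=\Phi(u(t,x))$ satisfies
\[
\dim_HG_g(E)=\dim_BG_g(E)=\tfrac32,\qquad\dim_HR_g(E)=1
\]
for all bounded Borel sets $E$ with $|E|>0$.
\item[(b)] Let $\gamma:\R\to\R$ be Lipschitz. For almost every $x$, the function $g(t)=\Phi(u(t,x+\gamma(t)))$ satisfies
\[
\dim_HG_g(E)=\dim_BG_g(E)=\tfrac74,\qquad\dim_HR_g(E)=1
\]
for all bounded Borel sets $E$ with $|E|>0$.
\end{itemize}
\end{theorem}

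Berry's time profiles correspond to $\gamma=0$, and oblique lines to linear $\gamma$.

\begin{corollary}\label{cor}
\mbox{}
\begin{itemize}
\item[(a)] Theorem \ref{main}(a) also holds for the solution of $i\partial_tv+\partial_x^2v+|v|^2v=0$ on $\R/2\pi\Z$, for data of bounded variation with a jump.
\item[(b)] Let a free quantum particle start from the uniform state in a rectangular box of $\R^d$ with Dirichlet boundary conditions. At almost every time, the graph of its probability density has Hausdorff dimension $d+\frac12$.
\end{itemize}
\end{corollary}

Berry also made predictions for boxes of arbitrary shape and for certain exceptional lines. We do not address those.

Our starting point is Jin's work \cite{Jin} on the graph and range of independent cascade functions. Jin restricts attention to pairs of points in Cantor-like sets of typical behaviour, and freezes the whole cascade except for one sub-cascade lying between the two points. The remaining variable moves the two local pieces of the graph relative to each other, with a bounded density, and does not alter either piece.

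The function \eqref{u} has no independent pieces, but its tangents contain a variable with the same effect. Their law is invariant under multiplication of $\partial_xu$ by a quadratic phase $e(-sx^2/2)$, which in optics is a thin lens. A weak lens hardly changes the picture near either of two distant points, while the increment between them changes by a non-constant analytic function of $s$. We have no density bound for this function. We therefore replace Jin's energy estimate by an ergodic argument, modelled on Ratner's shearing \cite{Rat83} and on Schmidt's essential values \cite{Sch}.

Section \ref{model} constructs the tangent processes. Section \ref{pfmain} derives Theorem \ref{main} from two results about them, Theorems \ref{tangent} and \ref{small}. Theorem \ref{general} is proved in Section \ref{pfgeneral}, and Theorems \ref{tangent} and \ref{small} in Section \ref{pfinter}. The lens argument, Proposition \ref{key}, occupies Section \ref{pfkey}.

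\section{Tangent processes of Talbot profiles}\label{model}

The setting of this section comes from the theory of theta sums. When $f$ has a single jump, the space process below is essentially the theta process of Cellarosi and Marklof \cite{CM}.

\subsection{Symmetries.}

On tempered distributions define
\begin{gather*}
T_a\varphi(x)=\varphi(x+a),\qquad M_b\varphi(x)=e(bx)\varphi(x),\qquad D_h\varphi(x)=h^{1/2}\varphi(hx),\\
Q_s\varphi(x)=e(-sx^2/2)\varphi(x),\qquad \widehat{S_t\varphi}(\xi)=e(-t\xi^2/2)\widehat\varphi(\xi).
\end{gather*}
The operators $zT_aM_b$ with $|z|=1$ form a Heisenberg group $\mathscr W$. The operators $S_t,Q_s,D_h$ generate the metaplectic group $\Mp$, a double cover of $\mathrm{SL}_2(\R)$ which normalizes $\mathscr W$ (see \cite[Chapter 4]{Fol}). They lie over the matrices
$\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$,
$\left(\begin{smallmatrix}1&0\\-s&1\end{smallmatrix}\right)$,
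$\left(\begin{smallmatrix}1/h&0\\0&h\end{smallmatrix}\right)$.
We have
\begin{gather}
T_wD_h=D_hT_{hw},\qquad S_wD_h=D_hS_{h^2w},\qquad Q_sD_h=D_hQ_{s/h^2},\label{comm}\\
S_{w/(1+sw)}\,Q_s=Q_{s(1+sw)}\,D_{1+sw}\,S_w\qquad(1+sw>0).\label{lens}
\end{gather}
Identity \eqref{lens} holds for the matrices, and lifts to $\Mp$ by continuity from $s=0$.

\subsection{The space of combs.}

Let $\Delta=\sum_{n\in\Z}\delta_n$. Write
\[
f'=\mu_a+\mu_c,\qquad \mu_a=\sum_{j}c_jT_{-y_j}\Delta ,
\]
where $y_1,y_2,\dots\in[0,1)$ are distinct, $c_j\neq0$, $\sum|c_j|<\infty$, and the measure $\mu_c$ has no atoms.

The Lie group $\mathbf G_n=\mathscr W^n\rtimes\Mp$ acts on $n$-tuples of distributions, with $\Mp$ acting diagonally. The stabilizer $\Gamma_n$ of $(\Delta,\dots,\Delta)$ is a lattice. Indeed, the elements of $\mathscr W$ having $\Delta$ as an eigenvector are those with $a,b\in\Z$. Hence $\Gamma_n\cap\mathscr W^n\cong\Z^{2n}$ is discrete and cocompact in $\mathscr W^n$, and the image of $\Gamma_n$ in $\mathrm{SL}_2(\R)$ lies in $\mathrm{SL}_2(\Z)$. The image is all of $\mathrm{SL}_2(\Z)$, since $\widehat\Delta=\Delta$ and $Q_1\Delta=M_{1/2}\Delta$.

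Put $\Omega_n=\mathbf G_n/\Gamma_n$. If $f$ has $n<\infty$ jumps let $\Omega=\Omega_n$. Otherwise let $\Omega$ be the inverse limit of the $\Omega_n$. The maps $\Omega_{n+1}\to\Omega_n$ are proper, so $\Omega$ is locally compact and second countable. The group $\mathscr W\rtimes\Mp$ acts on $\Omega$ diagonally and continuously.

A point $p\in\Omega$ is a sequence of distributions $\Theta_j=AW_j\Delta$, with $A\in\Mp$ and all $W_j$ in a fixed compact subset of $\mathscr W$. Therefore
\[
\omega(p)=\sum_jc_j\Theta_j
\]
is a weakly continuous and equivariant map into the tempered distributions. The point $p_*=(T_{-y_j}\Delta)_j$ satisfies $\omega(p_*)=\mu_a$.

\subsection{The space and time processes.}

The pairing $\langle\cdot,\cdot\rangle$ is bilinear. Put $\check\varphi(\xi)=\widehat\varphi(-\xi)$ and
\[
\|\varphi\|_*=\sum_{i\in\Z}2^{i/2}\sup_{2^i\le|\xi|<2^{i+1}}|\check\varphi(\xi)| .
\]
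We call a probability measure $\PP$ on $\Omega$ \emph{admissible} if:
\begin{itemize}
\item[(A1)] $\PP$ is invariant under $\Mp$ and under all $T_a$;
\item[(A2)] $\EE|\langle\omega,\varphi\rangle|^2\le C\|\varphi\|_*^2$ for all Schwartz functions $\varphi$;
\item[(A3)] $\omega\ne0$ almost surely.
\end{itemize}

We treat space and time together, with the following notation.
\[
\renewcommand{\arraystretch}{2.1}
\begin{array}{c|c|c|c|c|c}
 &\alpha&U_w&\check k_w(\xi)&\psi_s(w)&m_s(w)\\ \hline
\text{space}&1/2&T_w&\dfrac{e(w\xi)-1}{2\pi i\xi}&w&e(-sw^2/2)\\
\text{time}&1/4&S_w&\dfrac{e(-w\xi^2/2)-1}{2\pi i\xi}&\dfrac{w}{1+sw}&(1+sw)^{-1/2}
\end{array}
\]
Fix a smooth even function $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Define Schwartz functions $k^j_w$ by $\check k_w^j(\xi)=\check k_w(\xi)\chi(2^{-j}\xi)$. Since $|\check k_w(\xi)|\le1/|\xi|$,
\begin{equation}\label{tail}
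\sup_w\|k_w-k_w^j\|_*\le C2^{-j/2}.
\end{equation}
Let $\PP$ be admissible. By (A2) and \eqref{tail}, for each $w$ the continuous functions $X^j(w,p)=\langle\omega(p),k^j_w\rangle$ converge almost surely and in $L^2(\PP)$. Their limit $X(w,p)$, set equal to $0$ where it does not exist, is the \emph{space process} or the \emph{time process} of $\PP$. For $L>0$ write $p^L=D_{L^{2\alpha}}p$.

\begin{lemma}\label{rules}
\mbox{}
\begin{itemize}
\item[(a)] For all $v,w\in\R$ and $L>0$, almost surely
\[
X(w+v,p)=X(w,p)+X(v,U_wp),\qquad X(Lw,p)=L^\alpha X(w,p^L).
\]
In particular $\EE|X(w)|^2=C|w|^{2\alpha}$.
\item[(b)] Almost surely, the distributional derivative of $X$ is given on Schwartz functions by $\langle X',\theta\rangle=\langle\omega,\theta^\sharp\rangle$. Here $\theta^\sharp=\theta$ in the space case, and $(\theta^\sharp)^{\vee}(\xi)=-\frac\xi2\,\widehat\theta(\xi^2/2)$ in the time case.
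\item[(c)] For each $s\ge0$, almost surely, for almost all $w,w'>0$,
\[
X(\psi_s(w'),Q_sp)-X(\psi_s(w),Q_sp)=I_s(w,w';p),
\]
where
\[
I_s(w,w';p)=m_s(w')X(w',p)-m_s(w)X(w,p)-\int_w^{w'}m_s'(v)X(v,p)\,dv .
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) The first identity holds for each $X^j$. For the second, use $h^{1/2}\check k_w(h\xi)=L^{-\alpha}\check k_{Lw}(\xi)$ with $h=L^{2\alpha}$. By (A2), dilating the cut-off does not change the limit.

(b) Integration by parts in $w$ gives $-\int\theta'(w)\check k_w(\xi)\,dw=(\theta^\sharp)^\vee(\xi)$. Multiply by $\chi(2^{-j}\xi)$, pair with $\omega$ and let $j\to\infty$, using \eqref{tail}. By separability the null set can be chosen independently of $\theta$.

(c) It suffices to show that $w\mapsto X(\psi_s(w),Q_sp)$ has distributional derivative $m_sX'(\cdot,p)$ on $(0,\infty)$. In the space case this is the definition of $Q_s$. In the time case, suppose first that $\omega$ is a Schwartz function. The distribution $\theta\mapsto\langle\omega,\theta^\sharp\rangle$ is then the function $w\mapsto\frac{i}{4\pi}\partial_x(S_w\omega)(0)$, and \eqref{lens} gives
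\[
\psi_s'(w)\,\partial_x(S_{\psi_s(w)}Q_s\omega)(0)=(1+sw)^{-2}(1+sw)^{3/2}\,\partial_x(S_w\omega)(0).
\]
This is the required identity. When tested against a function in $C_c^\infty(0,\infty)$, each side is the pairing of $\omega$ with a Schwartz function. So the identity extends to all tempered $\omega$.
\end{proof}

\section{Proof of Theorem \ref{main}.}\label{pfmain}

We use two intermediate results.

\begin{theorem}\label{tangent}
For almost every $(t,x)$ there is an admissible measure whose space process is the $\frac12$-tangent of $u(t,\cdot)$ at $x$, and whose time process is the $\frac14$-tangent of $u(\cdot,x)$ at $t$.
\end{theorem}

\begin{theorem}\label{small}
Let $X$ be the space or time process of an admissible measure. Then $\Re(\zeta X)$ is spread for every $\zeta\in\C\setminus\{0\}$.
\end{theorem}

They yield lower bounds in the following way.

\begin{lemma}\label{transfer}
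Let $v:\R\to\C$ be Borel. Suppose that at almost every point its $\alpha$-tangent is a non-zero multiple of a process $X$ as in Theorem \ref{small}. Then $g=\Phi\circ v$ satisfies the hypothesis of Theorem \ref{general}.
\end{lemma}

\begin{proof}
At a density point of a level set of $v$ the tangent is $0$, which is not spread. So all level sets of $v$ are null. Hence, for almost every $x$, the function $\Phi$ has a derivative $z\mapsto\Re(\zeta z)$ at $v(x)$, with $\zeta\ne0$. As $r\to\infty$, the difference $g_{x,r}-\Re(\zeta v_{x,r})$ tends to $0$ uniformly on $\{|v_{x,r}|\le A\}$, for each $A$. By tightness, the mean over $r\in[0,N]$ of $|\{|v_{x,r}|>A\}|$ is small for large $A$, uniformly in large $N$. So the tangent of $g$ is the image of the tangent of $v$ under $z\mapsto\Re(\zeta z)$. It is spread by Theorem \ref{small}.
\end{proof}

For the upper bounds we recall the classical major arc estimate. Put $\varphi(\xi)=(\chi(\xi)-\chi(2\xi))/(2\pi i\xi)$ and
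\[
K_N(t,x)=\frac1N\sum_n\varphi(n/N)\,e(nx-n^2t/2).
\]
Then $u=\widehat f(0)+\sum_Nu_N$, where $N=1,2,4,\dots$ and $u_N(t,\cdot)=K_N(t,\cdot)*f'$ on $\R/\Z$. By Dirichlet's theorem, write $-t/2=a/q+\beta$ with $(a,q)=1$, $q\le N$ and $|\beta|\le1/(qN)$. Put $\lambda=1+N^2|\beta|$, so that $q\lambda\le2N$. Poisson summation gives
\[
K_N(t,x)=\sum_{m\in\Z}\frac1q\sum_{l=1}^qe\Big(\frac{al^2+ml}q\Big)\int\varphi(y)\,e\big(\beta N^2y^2+N(x-\tfrac mq)y\big)\,dy .
\]
The Gauss sum has modulus at most $\sqrt{2q}$. The integral is $O(\lambda^{-1/2})$ by van der Corput's lemma. If $N|x-m/q|\ge16\lambda$, it is $O((N|x-m/q|)^{-2})$ by two integrations by parts. Hence
\begin{equation}\label{weyl}
|K_N(t,x)|\le\frac C{\sqrt{q\lambda}}\sum_{m\in\Z}\Big(1+\frac N\lambda\Big|x-\frac mq\Big|\Big)^{-2}.
\end{equation}
The last sum is $O(1)$, and its integral over $x\in[0,1]$ equals $2q\lambda/N$.

\subsection{Proof of Theorem \ref{main}(a).}

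The lower bound for the graph and the assertion on the range follow from Theorem \ref{tangent}, Fubini's theorem, Lemma \ref{transfer} and Theorem \ref{general}.

The upper bound is known \cite{KR,Rod}. For almost every $t$ and every $\epsilon>0$ we have $|\beta|\ge cq^{-2-\epsilon}$, so $q\lambda\ge c'N^{1-\epsilon}$. By \eqref{weyl}, $\|u_N(t,\cdot)\|_\infty\le CN^{-1/2+\epsilon}$. Thus $u(t,\cdot)$ and $g$ are H\"older of every order less than $1/2$, and $\overline{\dim}_BG_g(E)\le3/2$. \qed

\subsection{Proof of Theorem \ref{main}(b).}

The map $(t,x)\mapsto(t,x+\gamma(t))$ preserves Lebesgue measure, so Theorem \ref{tangent} applies at $(t,x+\gamma(t))$ for almost every $(t,x)$. With $\tau=2^{-r}w$, the rescaled increments along the curve and along the line of constant position differ by
\[
d_r(w)=2^{r/4}\big(u(t+\tau,x+\gamma(t+\tau))-u(t+\tau,x+\gamma(t))\big).
\]
The evolution is unitary and $\|f(\cdot+a)-f\|_2^2\le C|a|$. Therefore $\int_0^1|d_r(w)|^2dx\le C2^{-r/2}$ for $|w|\le1$, and $\int_0^\infty\|d_r\|^2_{L^2[-1,1]}dr<\infty$ for almost every $(t,x)$. So the two tangents agree. The lower bound and the assertion on the range follow as in (a).

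For the upper bound, divide a fixed time interval with integer endpoints into intervals $I$ of length $\delta=2^{-k}$. For a function $v(t,x)$ put
\[
\mathcal O(v)=\int_0^1\sum_I\operatorname*{Osc}_{t\in I}v(t,x+\gamma(t))\,dx .
\]
Bounding the oscillation by the integral of the derivative and using Parseval's identity, we get $\mathcal O(u_N)\le CN^{3/2}$. So the terms with $N<\delta^{-1/2}$ contribute $O(\delta^{-3/4})$.

Let $N\ge\delta^{-1/2}$. Sort the times $t$ into $O(\log^2N)$ classes according to the powers of two $q_0,\lambda_0$ with $q\in[q_0,2q_0)$ and $\lambda\in[\lambda_0,2\lambda_0)$. Fix a class and put $A=q_0\lambda_0$. The class is covered by $O(q_0^2)$ arcs of length $O(\lambda_0/N^2)$, one for each fraction $a/q$. Each arc meets $O(\lambda_0)$ intervals $I$, because $N^2\delta\ge1$.

On an arc, $\gamma$ varies by $O(\lambda_0/N^2)$. By \eqref{weyl}, the supremum of $|K_N(t,x+\gamma(t))|$ over the times of the class attached to $a/q$ is therefore $O(A^{-1/2})$, and its integral in $x$ is $O(A^{-1/2}\cdot A/N)$. The contribution of the class to $\int_0^1\sum_I\sup_{t\in I}|K_N(t,x+\gamma(t))|\,dx$ is thus at most
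\[
CA^{-1/2}\min\Big(\frac1\delta,\ \frac{q_0^2\lambda_0A}{N}\Big)\le\frac C\delta A^{-1/2}\min\Big(1,\frac{\delta A^3}N\Big)\le\frac C\delta\Big(\frac\delta N\Big)^{1/6}.
\]
Convolution with the finite measure $f'$ only changes the constant. Summing over the classes and over $N$, we obtain
\[
\mathcal O(u)\le C\delta^{-3/4}\log^2(1/\delta).
\]
By the Borel--Cantelli lemma, for almost every $x$ and every $\epsilon>0$ we have $\sum_I\operatorname{Osc}_Ig\le\delta^{-3/4-\epsilon}$ for large $k$. The graph is then covered by $O(\delta^{-7/4-\epsilon})$ squares of side $\delta$. \qed

\subsection{Proof of Corollary \ref{cor}.}

(a) Erdo\u{g}an and Tzirakis \cite{ET} proved that if $v_0\in H^s$ with $s>0$, and $a<\min(2s,1/2)$, then $v(t)-e^{ict}e^{it\partial_x^2}v_0\in H^{s+a}$ for all $t$. Here $c$ is a real constant depending on $\|v_0\|_2$. Our data lie in $H^s$ for all $s<1/2$, so this remainder $n$ lies in $H^\sigma$ for all $\sigma<1$.

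In particular $n$ is H\"older of every order less than $1/2$, which gives the upper bound. Also $\int\|n_{x,r}\|^2_{L^2[-1,1]}dx\le C2^{-r/2}$, so $n$ does not affect the $\frac12$-tangent at almost any point. After a linear change of variables, Lemma \ref{transfer} applies.

(b) By odd reflection and separation of variables, the density is a product $g_1(x_1)\cdots g_d(x_d)$ of functions as in Theorem \ref{main}(a), up to linear changes of variables. H\"older continuity gives the upper bound $d+\frac12$. For a set of $(x_2,\dots,x_d)$ of positive measure we have $g_2\cdots g_d\neq0$, and the corresponding slice of the graph has dimension $3/2$. The slicing inequality \cite[Theorem 7.7]{Mat} gives the lower bound $(d-1)+\frac32$. \qed

\section{Proof of Theorem \ref{general}.}\label{pfgeneral}

\subsection{A Cantor-like subset of $E$.}

We may assume $E\subset[0,1)$. Fix $0<\eta<\alpha/10$. Let $b=2^\ell$ with $b^\eta\ge4$, and put $\delta_k=b^{-k}$. Call $k$ \emph{good for $x$} if
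\begin{align}
\big|\{x':|x'-x|\le\delta_k,\ |g(x')-g(x)|\le3b^{2\eta}\delta_{k+1}^\alpha\}\big|&\le b^{-\alpha+5\eta}\delta_k,\label{G1}\\
\big|\{x':|x'-x|\le\delta_{k+1},\ |g(x')-g(x)|>b^{2\eta}\delta_{k+1}^\alpha\}\big|&\le\delta_{k+1}/2.\label{G2}
\end{align}
Put $\epsilon=3b^{2\eta-\alpha}$. Let $\mathscr B_\ell$ be the closed set of those $Y\in L^0[-1,1]$ for which
\[
|\{|Y|\le\epsilon\}|\ge\epsilon^{1-\eta}\qquad\text{or}\qquad|\{|Y|\ge b^\eta\}|\ge b^{-\eta}/2 .
\]
Suppose that $g_{x,r}\notin\mathscr B_\ell$. If $2^{-r}\in[\delta_k,b^\eta\delta_k]$, then \eqref{G1} holds, because $b^\eta\epsilon^{1-\eta}\le3b^{-\alpha+4\eta}$. If $2^{-r}\in[\delta_{k+1},b^\eta\delta_{k+1}]$, then \eqref{G2} holds. So if $k$ is not good, then $g_{x,r}\in\mathscr B_\ell$ for all $r$ in an interval of length $\eta\ell$ ending at $k\ell$ or at $(k+1)\ell$.

Let $Y$ be the tangent at $x$. By the portmanteau theorem, the integers which are not good for $x$ have upper density at most $2\eta^{-1}\PP(Y\in\mathscr B_\ell)$. This tends to $0$ as $\ell\to\infty$, by \eqref{spread} and the inequality $|\{|Y|\ge b^\eta\}|\le b^{-2\eta}\|Y\|_2^2$.

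We can therefore fix $\ell$, $N_0$ and a Borel set $E'\subset E$ with $|E'|>0$ such that, for all $x\in E'$ and $N\ge N_0$, all but at most $\eta N$ of the integers $0\le k<N$ are good for $x$.

\subsection{The mass of a rectangle.}

Fix $y\in\R$. Call a $b$-adic interval of generation $k+1$ \emph{marked} if it contains a point $x$ for which $k$ is good and $|g(x)-y|\le\delta_{k+1}^\alpha$. By \eqref{G2}, we have $|g-y|\le(b^{2\eta}+1)\delta_{k+1}^\alpha$ on at least half of each marked interval.

Suppose that an interval of generation $k$ has a marked child, and apply \eqref{G1} at the corresponding point $x$. We find that its marked children have total length at most $2b^{-\alpha+5\eta}\delta_k$.

Now let $I$ have generation $n$, and let $N\ge\max(n,N_0)$. A point $x\in E'\cap I$ with $|g(x)-y|\le\delta_N^\alpha$ lies in a marked interval of generation $k+1$ for all but at most $\eta N$ values of $k\in[n,N)$. There are at most $2^N$ choices for this set of values. Hence
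\begin{equation}\label{rect}
\begin{split}
\big|\{x\in E'\cap I:|g(x)-y|\le\delta_N^\alpha\}\big|&\le\delta_n\,2^N(2b^{5\eta})^Nb^{-\alpha(N-n-\eta N)}\\
&\le\delta_n\,b^{-\alpha(N-n)+7\eta N}.
\end{split}
\end{equation}

Take $N=\lfloor n/\alpha\rfloor$, so that $\delta_N^\alpha\ge\delta_n$. By \eqref{rect}, Lebesgue measure on $E'$, lifted to the graph, gives mass $O(\delta_n^{2-\alpha-7\eta/\alpha})$ to every square of side $\delta_n$. Taking $n=0$ instead, we see that its image under $g$ gives mass $O(\rho^{1-7\eta/\alpha})$ to every interval of length $\rho$. The mass distribution principle, followed by $\eta\to0$, proves the theorem. \qed

\section{Proof of Theorem \ref{tangent} and Theorem \ref{small}.}\label{pfinter}

\subsection{Averages over scales.}

Throughout this subsection and the next, $h=2^{-r}$. For a finite complex measure $\mu$ on $\R/\Z$ and $\|\varphi\|_*<\infty$, define functions of $(t,x)\in[0,2]\times[0,1]$ by
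\begin{gather*}
[\mu,\varphi]_r=h^{1/2}\sum_{n\ne0}\widehat\mu(n)\,e(nx-n^2t/2)\,\check\varphi(hn),\\
A_N(\mu,\varphi)=\Big(\frac1N\int_0^N|[\mu,\varphi]_r|^2dr\Big)^{1/2}.
\end{gather*}
The series converges in $L^2$. For a Schwartz function $\varphi$ we have $[\mu,\varphi]_r=\langle D_hS_tT_x\mu,\varphi\rangle+O(h^{1/2})$. Put $\sigma(\mu)^2=\sum_y|\mu(\{y\})|^2$.

\begin{lemma}\label{orth}
We have $\|\sup_{N\ge1}A_N(\mu,\varphi)\|_2\le C\|\mu\|\,\|\varphi\|_*$, and almost everywhere
\[
\limsup_{N\to\infty}A_N(\mu,\varphi)\le C\sigma(\mu)\|\varphi\|_* .
\]
\end{lemma}

\begin{proof}
By Minkowski's inequality and dominated convergence, we may assume that $\check\varphi$ vanishes outside one annulus $2^i\le|\xi|<2^{i+1}$. Split $|[\mu,\varphi]_r|^2$ into its diagonal part
\[
a_r=h\sum_n|\widehat\mu(n)|^2|\check\varphi(hn)|^2\le4\|\mu\|^2\|\varphi\|_*^2
\]
and its off-diagonal part $b_r(t,x)$. By Wiener's theorem, $\limsup_ra_r\le4\sigma(\mu)^2\|\varphi\|_*^2$.

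As in Zygmund's $L^4$ estimate, a pair $n\ne m$ is determined by $(n-m,n^2-m^2)$. Hence $\|b_r\|_2\le Ca_r$, and $b_r$ is orthogonal to $b_{r'}$ when $|r-r'|\ge1$. It follows that
\[
\Big\|\frac1N\int_0^Nb_r\,dr\Big\|_2\le CN^{-1/2}\|\mu\|^2\|\varphi\|_*^2 .
\]
This is summable along $N=2^k$, which proves both claims along that sequence. Finally, $A_N^2\le2A_{2^k}^2$ for $2^{k-1}\le N\le2^k$.
\end{proof}

\subsection{Proof of Theorem \ref{tangent}.}

We need the following result. Its first assertion is due to Ratner \cite{Rat91}. The second is a special case of the pointwise equidistribution theorems of Shi \cite{Shi} and of Prohaska, Sert and Shi \cite{PSS}.

\begin{quote}\itshape
Let $\Gamma$ be a lattice in a real Lie group $\mathbf G$, and let $\mathbf H\subset\mathbf G$ be a connected subgroup which is a finite cover of $\mathrm{SL}_2(\R)$. Let $(a_r)$ be a non-trivial diagonal one-parameter subgroup of $\mathbf H$, and let $(n_t)$ be the unipotent subgroup of $\mathbf H$ expanded by conjugation by $a_1$. For every $p\in\mathbf G/\Gamma$, the closure of $\mathbf Hp$ is the support of a homogeneous probability measure $\nu$, which is $\mathbf H$-invariant and ergodic. For almost every $t$, the measures $\frac1N\int_0^N\delta_{a_rn_tp}\,dr$ converge weakly to $\nu$.
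\end{quote}

\noindent\textbf{Step 1: the measure.}
Put $\pi_r=D_hS_tT_xp_*$. For each $x$, apply the quoted result in every $\Omega_n$, with $\mathbf H=\Mp$ and the starting point $T_xp_*$. By Fubini's theorem, for almost every $(t,x)$ the measures $\frac1N\int_0^N\delta_{\pi_r}dr$ converge on every $\Omega_n$. They therefore converge on $\Omega$, to an $\Mp$-invariant probability measure $\PP=\PP_{t,x}$.

Let $F\in C_c(\Omega)$, $\theta\in C_c(\R^2)$ and $a\in\R$. By \eqref{comm}, applying $T_a$ to $\pi_r$ amounts to replacing $x$ by $x+ha$. Hence
\[
\iint\theta(t,x)\big(F(T_a\pi_r)-F(\pi_r)\big)\,dt\,dx\longrightarrow0\qquad(r\to\infty).
\]
Averaging in $r$ shows that $\PP_{t,x}(F\circ T_a)=\PP_{t,x}(F)$ almost everywhere. Using countably many $F$ and $a$, we obtain (A1).

The function $|\langle\omega(p),\varphi\rangle|^2$ is continuous and non-negative, and $\omega(\pi_r)=D_hS_tT_x\mu_a$. So Lemma \ref{orth} gives (A2) for a countable dense set of Schwartz functions. Fatou's lemma extends it to all of them.

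For $j>1$, the set $\{\Theta_j\in\C\Theta_1\}\subset\Omega_j$ is closed and $\Mp$-invariant, and does not contain the starting point. So it does not contain the support of the limit measure, and by ergodicity it is null. Take $p=(AW_j\Delta)_j$ outside all these sets. Each $W_j\Delta$ is a joint eigenvector of the commuting operators $T_aM_b$, $(a,b)\in\Z^2$, and for $j>1$ its character differs from that of $W_1\Delta$. Average $T_aM_bA^{-1}\omega(p)$ over large squares of $\Z^2$, against the conjugate of the character of $W_1\Delta$. By dominated convergence the limit is $c_1W_1\Delta\ne0$. This proves (A3).

\medskip
\noindent\textbf{Step 2: the tangents.}
By \eqref{u}, the function $[f',k_w]_r$ is almost everywhere equal to
\[
h^{-1/2}\big(u(t,x+hw)-u(t,x)\big)\quad\text{or}\quad h^{-1/2}\big(u(t+h^2w,x)-u(t,x)\big),
\]
in the space and time case respectively. These are the rescaled increments in the definition of the tangents, with $r$ replaced by $2r$ in the time case. For $|w|\le1$,
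\[
[f',k_w]_r-X^j(w,\pi_r)=[\mu_c,k_w^j]_r+[f',k_w-k^j_w]_r+O(h^{1/2}).
\]
We apply Lemma \ref{orth} for each $w$, with $\sigma(\mu_c)=0$ and \eqref{tail}. Its maximal inequality allows us to integrate the resulting bounds in $w$. For almost every $(t,x)$ and all $j$ we get
\[
\limsup_{N\to\infty}\frac1N\int_0^N\int_{-1}^1\big|[f',k_w]_r-X^j(w,\pi_r)\big|^2dw\,dr\le C2^{-j}.
\]
The map $p\mapsto X^j(\cdot,p)$ is continuous into $L^2[-1,1]$. So the law of $X^j(\cdot,\pi_r)$, with $r$ uniform in $[0,N]$, converges to the law of $X^j$ under $\PP$. Also $X^j\to X$ in $L^2([-1,1]\times\Omega)$. Therefore the law of $w\mapsto[f',k_w]_r$ converges to that of $X$, in $L^2[-1,1]$ and hence in $L^0[-1,1]$. \qed

\subsection{Proof of Theorem \ref{small}.}\label{pfsmall}

Put $Y=\Re(\zeta X)$. Consider the map
\[
\mathcal T(p,y)=(U_1p,\ y+Y(1,p)),
\]
which preserves $\mathfrak m=\PP\otimes dy$. By Lemma \ref{rules}(a), $Y(n)/n\to0$ in probability. So $Y(1,\cdot)$ has mean zero on almost every ergodic component of $U_1$. Atkinson's theorem \cite{Atk} says that an integrable real cocycle of mean zero over an ergodic probability preserving map is recurrent. Hence $\mathcal T$ is conservative.

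Hopf's theorem \cite[\S2.2]{Aar} now gives the following for positive $F_1,F_2\in L^1(\mathfrak m)$. The Birkhoff sums of $F_1$ diverge almost everywhere, and the ratio of the sums of $F_2$ and $F_1$ converges to the conditional expectation of $F_2/F_1$, for the measure $F_1\mathfrak m$, on the invariant sets. We apply this to $\mathcal T$ and $\mathcal T^{-1}$, with
\[
F_i(p,y)=\int_0^1e^{-i|y+Y(w,p)|}\,dw\qquad(i=1,2).
\]
Thus, for almost every $(p,y)$, the limit
\begin{equation}\label{rho}
\rho(p,y)=\lim_{L\to\infty}\frac{\int_{-L}^Le^{-2|y+Y(w,p)|}\,dw}{\int_{-L}^Le^{-|y+Y(w,p)|}\,dw}
\end{equation}
exists, and the denominator tends to infinity. The quotients take values in $[0,1]$ and are $3$-Lipschitz in $y$. So, for almost every $p$, both statements hold for all $y$, and $\rho(p,\cdot)$ is continuous. Since the denominator diverges, Lemma \ref{rules}(a) gives, for each $w$ and almost every $p$,
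\begin{equation}\label{inv}
\rho(U_wp,\ y+Y(w,p))=\rho(p,y)\qquad\text{for all }y .
\end{equation}

The main point is the next proposition, proved in Section \ref{pfkey}.

\begin{proposition}\label{key}
For almost every $p$, the function $\rho(p,\cdot)$ is constant.
\end{proposition}

Granting this, $\rho$ is a $U_1$-invariant function of $p$ alone. For each $U_1$-invariant set $A$ we have $\int_{A\times\R}\rho F_1\,d\mathfrak m=\int_{A\times\R}F_2\,d\mathfrak m$, that is, $2\int_A\rho\,d\PP=\PP(A)$. Hence $\rho=1/2$.

Let $\Lambda(\lambda)=\int_{-1}^1e^{-\lambda|Y(w)|}dw$. By self-similarity, the quotient in \eqref{rho} at $y=0$ has the law of $\Lambda(2L^\alpha)/\Lambda(L^\alpha)$. So $\Lambda(2^{k+1})/\Lambda(2^k)\to1/2$ in probability. For $\eta>0$, the expected proportion of $k<n$ for which this ratio exceeds $2^{-1+\eta}$ therefore tends to $0$. All the ratios are at most $1$, so
\[
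\PP\big(\Lambda(2^n)>2^{-(1-2\eta)n}\big)\longrightarrow0 .
\]
Finally, $|\{w\in[-1,1]:|Y(w)|\le2^{-n}\}|\le3\Lambda(2^n)$. As $\eta$ is arbitrary, \eqref{spread} follows. \qed

\section{Proof of Proposition \ref{key}.}\label{pfkey}

\subsection{Main proof.}

We use the following lemma, proved in Section \ref{pfflat}.

\begin{lemma}\label{flat}
Almost surely, there is no interval on which $X$ (in the space case) or $Y$ (in the time case) is almost everywhere constant.
\end{lemma}

Suppose that $B=\{p:\rho(p,\cdot)\text{ is not constant}\}$ has positive probability. By \eqref{inv}, the measure $\PP_B=\PP(\,\cdot\mid B)$ is invariant under every $U_w$.

\medskip
\noindent\textbf{Step 1: good points.}
Let $\delta>0$ be small and $A$ large. By Lusin's theorem there is a compact set $\mathcal C\subset\Omega$ with $\PP(\mathcal C)>1-\delta$, on which the conclusion of Lemma \ref{flat} holds and the maps
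\[
p\mapsto\mathbf 1_B(p),\qquad p\mapsto\rho(p,\cdot)\in C(\R),\qquad p\mapsto X(\cdot,p)\in L^2[1,2]
\]
are continuous. Here $C(\R)$ carries locally uniform convergence. For $L\ge1$ put
\[
z_L(p,w,s)=U_{L\psi_s(w)}\,Q_{s/L^{4\alpha}}\,p .
\]
Call $(p,w)\in\Omega\times[1,2]$ \emph{$L$-good} if
\begin{itemize}
\item[(i)] $p^L\in\mathcal C$ and $|X(w,p^L)|\le A$;
\item[(ii)] $z_L(p,w,0)\in\mathcal C\cap B$;
\item[(iii)] $|\{s\in[0,r]:z_L(p,w,s)\notin\mathcal C\}|\le r/4$ for every $r\in(0,1]$.
\end{itemize}

Under $\PP_B\otimes dw$, conditions (i) and (ii) fail with probability at most $(2\delta+CA^{-2})/\PP(B)$. For (iii), consider the flow
\[
(p,w)\mapsto(Q_{s/L^{4\alpha}}p,\ \psi_s(w)).
\]
It preserves $\PP\otimes dw$ in the space case. In the time case it translates $1/w$, so it preserves $\PP\otimes w^{-2}dw$. We have $\psi_s(w)\in[\frac12,2]$ for $w\in[1,2]$ and $s\in[0,1]$. The set $\{(p,w):w\in[\frac12,2],\ U_{Lw}p\notin\mathcal C\}$ has measure at most $2\delta$. By the maximal ergodic inequality, (iii) fails with probability at most $C\delta/\PP(B)$. We can thus fix $\delta$ and $A$ so that
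\begin{equation}\label{good}
(\PP_B\otimes dw)\{(p,w)\text{ is not $L$-good}\}\le1/6\qquad\text{for all }L\ge1 .
\end{equation}

The next lemma, proved in Section \ref{pfpairs}, provides distant good points at nearly the same height.

\begin{lemma}\label{pairs}
Let $M=2^{13}$. For arbitrarily large $L$, there is a set of positive measure of triples $(p,w,w')$ such that $(p,w)$ and $(p,w')$ are $L$-good,
\[
w'-w\ge1/M\qquad\text{and}\qquad|Y(Lw',p)-Y(Lw,p)|\le1 .
\]
\end{lemma}

\noindent\textbf{Step 2: varying the lens.}
Let $q=Q_{s/L^{4\alpha}}p$. By \eqref{comm}, $q^L=Q_s(p^L)$. So Lemma \ref{rules} gives, for almost all $(p,w,w',s)$,
\[
Y(L\psi_s(w'),q)-Y(L\psi_s(w),q)=L^\alpha F(s),\qquad F(s)=\Re\big(\zeta I_s(w,w';p^L)\big).
\]
Applying \eqref{inv} twice at $q$, we find that for almost every triple and almost every $s\in[0,1]$,
\begin{equation}\label{shift}
\rho\big(z_L(p,w,s),\,y\big)=\rho\big(z_L(p,w',s),\ y+L^\alpha F(s)\big)\qquad\text{for all }y .
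\end{equation}
Also $L^\alpha F(0)=Y(Lw',p)-Y(Lw,p)$ for almost every triple.

Choose $L_k\to\infty$ and triples $(p_k,w_k,w_k')$ as in Lemma \ref{pairs}, outside these null sets. Write $F_k(s)$, $z_k(s)$ and $z_k'(s)$ for the corresponding function and points. Then $|L_k^\alpha F_k(0)|\le1$. By (i) and (ii) we may pass to a subsequence along which
\begin{gather*}
w_k\to w,\qquad w_k'\to w'>w,\qquad p_k^{L_k}\to\bar p\in\mathcal C,\\
X(w_k,p_k^{L_k})\to a,\qquad X(w_k',p_k^{L_k})\to a',\\
z_k(0)\to z\in\mathcal C\cap B,\qquad z_k'(0)\to z'\in\mathcal C\cap B.
\end{gather*}
Define a distribution $\tau$, supported in $[w,w']\subset[1,2]$, by
\[
\tau(\theta)=\zeta\Big(\theta(w')a'-\theta(w)a-\int_w^{w'}\theta'(v)X(v,\bar p)\,dv\Big).
\]
On $(w,w')$ it equals $\zeta X'(\cdot,\bar p)$. The real-analytic functions $F_k$ extend holomorphically to $|s|<1/2$. They converge uniformly on $|s|\le1/4$ to the extension of $F_\infty(s)=\Re\tau(m_s)$, and $F_\infty(0)=0$.

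We claim that $F_\infty\not\equiv0$. Suppose the contrary. In the time case $m_s$ is real, and the binomial series shows that $\Re\tau$ annihilates all polynomials. So $\Re\tau=0$, and $Y(\cdot,\bar p)$ is constant on $(w,w')$. In the space case, $s\mapsto\tau(m_s)$ is the Fourier transform of the image of $\tau$ under $v\mapsto v^2/2$, which is supported in $[\frac12,2]$. Its complex conjugate is the transform of a distribution supported in $[-2,-\frac12]$. Their sum vanishes on $\R$ by analyticity, so $\tau=0$, and $X(\cdot,\bar p)$ is constant on $(w,w')$. Both conclusions contradict $\bar p\in\mathcal C$.

\medskip
\noindent\textbf{Step 3: a displacement of size one.}
Put $G_k=L_k^\alpha F_k$. Since $F_\infty$ is not constant, for large $k$ there are radii $r_k\to0$ with
\[
\max_{s\in\C,\ |s|\le r_k}|G_k(s)-G_k(0)|=1 .
\]
Let $n\ge1$ be the order of the zero of $F_\infty$ at $0$, and write $F_k(s)=\sum_ia_{k,i}s^i$. We have $|a_{k,i}|\le C4^i$, and $|a_{k,n}|\ge c>0$ for large $k$. Cauchy's inequalities give $L_k^\alpha|a_{k,i}|r_k^i\le1$ for $i\ge1$. In particular $L_k^\alpha r_k^n\le1/c$, and so
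\[
\sum_{i>n}L_k^\alpha|a_{k,i}|r_k^i=O(r_k).
\]
Along a further subsequence, $G_k(r_k\sigma)$ therefore converges uniformly on $|\sigma|\le1$ to a real polynomial $\Pi(\sigma)$. It is not constant, because $\max_{|\sigma|\le1}|\Pi(\sigma)-\Pi(0)|=1$.

\medskip
\noindent\textbf{Step 4: the two local pictures do not move.}
We have $z_L(p,w,s)=\mathbf g\,z_L(p,w,0)$, where $\mathbf g=U_{L\psi_s(w)}Q_{s/L^{4\alpha}}U_{-Lw}$. A direct computation in the space case, and \eqref{lens} in the time case, give respectively
\[
\mathbf g=e(-sw^2/2)\,M_{-sw/L}\,Q_{s/L^2},\qquad\mathbf g=Q_{s(1+sw)/L}\,D_{1+sw}.
\]
In both cases $\mathbf g$ tends to the identity as $s\to0$, uniformly in $L\ge1$ and $w\in[1,2]$. Hence $z_k(r_k\sigma)\to z$ and $z_k'(r_k\sigma)\to z'$ for every $\sigma\in[0,1]$.

Let $\Sigma_k$ be the set of $\sigma\in[0,1]$ for which both of these points lie in $\mathcal C$ and \eqref{shift} holds at $s=r_k\sigma$. By (iii), $|\Sigma_k|\ge1/2$. So $\Sigma=\limsup_k\Sigma_k$ has measure at least $1/2$. For $\sigma\in\Sigma$, pass to the limit in \eqref{shift} along those $k$ with $\sigma\in\Sigma_k$. Continuity on $\mathcal C$ gives
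\[
\rho(z,y)=\rho(z',\,y+\Pi(\sigma))\qquad(y\in\R,\ \sigma\in\Sigma).
\]
Thus every number $\Pi(\sigma)-\Pi(\sigma')$ with $\sigma,\sigma'\in\Sigma$ is a period of $\rho(z',\cdot)$. A continuous function on $\R$ with uncountably many periods is constant. This contradicts $z'\in B$. \qed

\subsection{Proof of Lemma \ref{flat}.}\label{pfflat}

Let $V=X$ in the space case and $V=Y$ in the time case. Let $N_r$ be the event that $V$ is almost everywhere constant on $(-r,r)$, for $0<r\le\infty$. These events decrease with $r$, and by self-similarity $\PP(N_r)$ does not depend on $r<\infty$. So $N_r=N_\infty$ up to a null set. By Lemma \ref{rules}(a), the same is true with $(-r,r)$ replaced by any interval with rational endpoints. It remains to show that $\PP(N_\infty)=0$. In the space case this is (A3), since $X'=\omega$.

In the time case, take $\theta$ with $\widehat\theta\in C_c^\infty(0,\infty)$. Then $(\bar\theta)^\sharp=0$, so Lemma \ref{rules}(b) gives
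\[
2\langle Y',\theta\rangle=\zeta\langle\omega,\theta^\sharp\rangle .
\]
The functions $(\theta^\sharp)^\vee$ obtained in this way are exactly the odd functions in $C_c^\infty(\R\setminus\{0\})$. So, almost surely on $N_\infty$, the distribution $\widehat\omega$ is even away from the origin.

Suppose that $\PP(N_\infty)>0$. By (A1) and Fubini's theorem, with positive probability there is a set of $a$ of positive measure for which $e(a\xi)\widehat\omega(\xi)$ is even away from the origin. For two such values $a,a'$ we get
\[
\big(e(2a\xi)-e(2a'\xi)\big)\,\widehat\omega(\xi)=0\qquad\text{on }\R\setminus\{0\}.
\]
Taking two incommensurable differences $a-a'$, we see that $\widehat\omega$ is supported at $0$. So $\omega(p)$ is a polynomial, and $D_h\omega(p)\to0$ as $h\to0$. By Poincar\'e recurrence, almost every $p$ is a limit of points $D_hp$ with $h\to0$. Hence $\omega(p)=0$ with positive probability, contrary to (A3). \qed

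\subsection{Proof of Lemma \ref{pairs}.}\label{pfpairs}

Let $p$, $y$, $w$ be independent, where $p$ has law $\PP_B$, $y$ is uniform in $[0,1]$ and $w$ is uniform in $[1,2]$. With $H$ denoting Shannon entropy, put
\[
Z=\lfloor y+Y(Lw,p)\rfloor,\qquad J=\lfloor M(w-1)\rfloor,\qquad\mathcal H(L)=H(Z\mid p,y).
\]
An integer random variable with first absolute moment $m$ has entropy at most $\log(1+m)+C$. So Lemma \ref{rules}(a) gives $\mathcal H(L)\le\alpha\log L+C$ for $L\ge1$. Since $\alpha\le1/2$, there are infinitely many powers $L$ of $M$ with
\[
\mathcal H(L)-\mathcal H(L/M)\le\tfrac23\log M .
\]

For every $a$, the pair $(U_ap,\ y+Y(a,p)\bmod1)$ has the same law as $(p,y)$. By Lemma \ref{rules}(a), $\mathcal H(L)$ is therefore unchanged when $Lw$ is replaced by a uniform point of any other interval of length $L$. In particular $H(Z\mid J,p,y)=\mathcal H(L/M)$. For the values of $L$ just chosen,
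\begin{equation}\label{ent}
H(J\mid Z,p,y)=\log M-\mathcal H(L)+\mathcal H(L/M)\ge\tfrac13\log M .
\end{equation}

Suppose that for such an $L$ the triples in the statement form a null set. Two points with the same value of $Z$ have heights $Y$ within $1$ of each other. Two points whose values of $J$ differ by at least $2$ are at distance at least $1/M$. So, given $(Z,p,y)$ and given that $(p,w)$ is $L$-good, $J$ almost surely takes at most two values. Conditioning on whether $(p,w)$ is $L$-good and using \eqref{good}, we obtain
\[
H(J\mid Z,p,y)\le2\log2+\tfrac16\log M .
\]
For $M=2^{13}$ this contradicts \eqref{ent}. \qed

\end{document}
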